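\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\nG}{\nabla^{\Gamma}}

\begin{document}

\begin{center}
\rule{13cm}{1.5pt}\vspace{.5cm}

{\Large\bf A stability inequality for steep graphs\\[2mm]
and uniformly positive scalar curvature}

\vspace{.3cm}\rule{13cm}{1.5pt}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a complete Riemannian manifold of dimension $n\geq3$, let $K$ be half its scalar curvature, and suppose that
$$L=\Delta+V-aK$$
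is non-positive, where $V>0$ and $a>\frac{n-1}{2n}$. We prove that $M$ carries a complete metric of uniformly positive scalar curvature as soon as $\liminf r^2V$ exceeds an explicit constant. This constant and the bound on $a$ are both optimal.

The case $L=\Delta$ proves the rigidity half of Gromov's conjecture on the critical rate of decay of scalar curvature, in all dimensions, with the sharp constant $\frac{n-1}{n}$. The case $a=1$ extends the Schoen--Yau descent theorem to open manifolds: a complete two-sided stable minimal hypersurface of a manifold of uniformly positive scalar curvature has a complete metric of uniformly positive scalar curvature. No spin condition, bound on the geometry, or upper bound on the dimension is needed.
\end{abstract}

\section{Introduction}

Let $M^n$ be a two-sided minimal hypersurface of a manifold with scalar curvature $\widehat S$. Write $S$ for the scalar curvature of $M$ and put $K=S/2$, so that $K$ is the Gaussian curvature when $n=2$. By the Gauss equation, $M$ is stable if and only if
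$$\int_M\tfrac12\big(\widehat S+|A|^2\big)\phi^2\leq\int_M\big(|\nabla\phi|^2+K\phi^2\big)$$
for all $\phi$ with compact support. This is the case $a=1$ of the non-positivity of an operator
$$L=\Delta+V-aK .$$

D. Fischer-Colbrie and R. Schoen \cite{FCS} asked for which $a$ this condition restricts a complete surface. Building on an inequality of T. Colding and W. Minicozzi \cite{CM}, P. Castillon \cite{Ca} showed that the critical value is $1/4$. If $a>1/4$ and $V\geq c>0$, the Distance Lemma (see \cite{MPR}) forces the surface to be a sphere or a projective plane. J. M. Espinar and H. Rosenberg \cite{ER}, and later P. B\'erard and Castillon \cite{BC}, studied $a\leq1/4$ under hypotheses on the area growth.

The sphere and the projective plane are exactly the surfaces which have a complete metric with $S\geq1$. So the question in higher dimensions is this: \emph{if $L$ is non-positive on a complete manifold $M$ and $V\geq c>0$, does $M$ have a complete metric with $S\geq1$?}

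For closed $M$ and $a=1$, Schoen and S.-T. Yau \cite{SY1} found such a metric by a conformal change. This is the inductive step of their study of positive scalar curvature. On an open manifold the conformal change can destroy completeness, and there may be no solution in the conformal class (Remark \ref{rconf}). Particular obstructions to positive scalar curvature have been extended to operators like $L$; see for instance the band inequalities of S. Hirsch, D. Kazaras, M. Khuri and Y. Zhang \cite{HKKZ}, where the threshold for $a$ found below already appears. Such results do not produce a metric.

A related question has no operator in it. M. Gromov \cite[Section 3.6.1]{G2} conjectured that there is a critical constant $C_n$ with two properties (we follow the formulation in \cite{BGS}). If $C<C_n$, a manifold that has a complete metric with $S>0$ has one that also satisfies $S>C/r^2$ near infinity, $r$ being the distance to a point. If $C>C_n$, the existence of such a metric implies the existence of a complete metric with $S\geq1$. The second assertion is the rigidity half of the conjecture. For orientable $3$-manifolds it was proved for $C>64$ by F. Balacheff, T. Gil Moreno de Mora Sard\`a and S. Sabourau \cite{BGS}, and for the sharp range $C>2/3$ by S. Chen \cite{Ch}. Both proofs decompose the manifold as a connected sum. Chen also obtained topological obstructions for $n=4,5$ and $C>\frac{n-1}n$. To our knowledge the assertion was not known in any dimension $n\geq4$.

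We answer both questions with one construction, as follows. Section 2 introduces \emph{shielded} manifolds (Definition \ref{dshield}) and collects facts on graphs. In Section 3 we replace $M$ by a graph in $M\times\R$ which can be made as steep as we like, and we prove a stability inequality on it whose constants do not depend on the steepness. In Section 4 we deform the graph conformally and obtain

\vspace{.3cm}
{\bf Theorem \ref{tmain}:}

{\it A shielded manifold of positive scalar curvature and dimension $n\geq3$, complete or not, carries a complete metric with $S\geq1$.}
\vspace{.3cm}

In Section 5 we apply this to $L$. For $a>\frac{n-1}{2n}$ set
\begin{equation}\label{Lambda}
\Lambda(n,a)=\frac a2\cdot\frac{2a(n-1)-(n-2)}{2an-(n-1)} .
\end{equation}

{\bf Theorem \ref{tL}:}

{\it Let $M^n$, $n\geq3$, be complete. Suppose that $L=\Delta+V-aK$ is non-positive, with $a>\frac{n-1}{2n}$, $V>0$ and $\liminf_{r\to\infty}r^2V>\Lambda(n,a)$. Then $M$ carries a complete metric with $S\geq1$.}

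\vspace{.3cm}
{\bf Theorem \ref{tG}:}

{\it If $M^n$, $n\geq3$, has a complete metric with $S>0$ and $\liminf_{r\to\infty}r^2S>\frac{n-1}{n}$, then it has a complete metric with $S\geq1$.}
\vspace{.3cm}

The three constants $\frac{n-1}{2n}$, $\Lambda(n,a)$ and $\frac{n-1}n$ are sharp, and equality cannot be allowed in any of them (Proposition \ref{psharp}). For $n=2$ the first is Castillon's $1/4$. There are also versions of Huber type, with hypothesis and conclusion holding outside a compact set.

In Section 6 we return to hypersurfaces. In particular we prove

\vspace{.3cm}
{\bf Corollary \ref{cdescent}:}

{\it A manifold of dimension $n\geq3$ can be immersed as a complete two-sided stable minimal hypersurface in some manifold with $\widehat S\geq1$ if and only if it carries a complete metric with $S\geq1$.}
\vspace{.3cm}

We do not address the first half of Gromov's conjecture. Nor do we decide whether $V>0$ alone, in Theorem \ref{tL}, gives a complete metric with $S>0$.

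Several ingredients are borrowed. Shields are the potentials of Gromov's $\mu$-bubbles \cite{G1,G2}, and the name is taken from the shielding theorems that originate in \cite{LUY}. Our graphs solve a form of Jang's equation with the capillary term of Schoen and Yau \cite{SY2}, and the curvature identity on the graph is theirs. Keeping this term, to avoid singular limits in high dimensions, is an idea also found in recent work on scalar curvature, such as that of S. Brendle and Y. Wang on the positive energy theorem. Our contribution is the use of the capillary term to insert infinitely many necks, whose lengths are chosen after all other constants have been fixed. These necks make the final metric complete.

\section{Preliminaries}

Throughout, $(M,g)$ is a connected Riemannian manifold without boundary, of dimension $n\geq3$. It need not be orientable, and it is complete only when we say so. Potentials $V$ are smooth. We call $L$ \emph{non-positive} on an open set if $\int\phi L\phi\leq0$ for all smooth $\phi$ with compact support in it. This is equivalent to the existence of a smooth $u>0$ with $Lu\leq0$ on that set (see \cite{FCS,FC}).

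\begin{definition}\label{dshield}
A shield is a continuous function $h:M\to[-\infty,+\infty]$ such that $\{h>-\infty\}$ has compact closure, $h$ is smooth on $B=\{|h|<\infty\}$, $S>0$ on $\overline B$, and for some $\delta\in(0,1)$
\begin{equation}\label{shield}
2|\nabla h|\leq(1-\delta)\Big(S+\frac n{n-1}h^2\Big)\quad\text{on }B .
\end{equation}
We say that $M$ is shielded if every compact set is contained in $\{h=+\infty\}$ for some shield $h$.
\end{definition}

For a smooth function $f$ put
$$\nu=\frac1{\sqrt{1+|\nabla f|^2}},\qquad\cM f={\rm div}(\nu\nabla f).$$
Let $\Gamma=\{t=f(x)\}$ be its graph in $(M\times\R,g+dt^2)$. We identify $\Gamma$ with $M$, endowed with the metric $g_\Gamma=g+df^2$. The upward unit normal is $N=\nu(\partial_t-\nabla f)$, and the trace of the shape operator $A$ is $H=\cM f$. Let $\tau=|\nG t|=\sqrt{1-\nu^2}$. We have the standard identities
\begin{gather}
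\Delta_\Gamma t=H\nu,\qquad\nG\nu=-A(\nG t),\label{first}\\
S_\Gamma=S-2\,{\rm Ric}(N,N)+H^2-|A|^2,\label{gauss}\\
\Delta_\Gamma\nu+\big(|A|^2+{\rm Ric}(N,N)\big)\nu=-\langle\nG H,\nG t\rangle ,\notag
\end{gather}
where Ric is the Ricci tensor of $M\times\R$. The vector $\nG t=\partial_t-\nu N$ has vertical component $\tau^2$ and a horizontal component of length $\nu\tau$. So if $\cM f=q(x,f)$ with $\partial_tq\geq0$, then
\begin{equation}\label{jacobi}
-\frac{\Delta_\Gamma\nu}{\nu}\geq|A|^2+{\rm Ric}(N,N)-\tau|\nabla q| .
\end{equation}
Here and below, $\nabla$ is the gradient in the variable $x\in M$.

We need two classical estimates, of the type proved in \cite{CF} and \cite{Ko}. We give the proofs, since the dependence of the constants matters. In both, $X$ is a compact subset of a relatively compact open set $O$, and $f\in C^\infty(O)$.

\begin{lemma}\label{lheight}
There is a constant $\beta=\beta(X,O,g)\geq 0$ such that, for every increasing function $\sigma:\R\to\R$ and every $c\in\R$:
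\begin{enumerate}
\item if $\cM f\geq\sigma(f)-c$ on $O$, then $\sigma(f)\leq c+\beta$ on $X$;
\item if $\cM f\leq\sigma(f)-c$ on $O$, then $\sigma(f)\geq c-\beta$ on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smooth $\zeta\leq1$ such that $\zeta=1$ on $X$, the set $\{\zeta\geq0\}$ is a compact subset of $O$, and $0$ is a regular value. Let $w=-\log\zeta\geq0$ on $\{\zeta>0\}$. The graph of $w$ is the zero set of $\zeta(x)-e^{-t}$. Along this graph, that function has bounded Hessian, and its gradient has squared length $|\nabla\zeta|^2+\zeta^2$, which is bounded away from zero. Hence $|\cM w|\leq\beta$ for some constant $\beta$.

The function $f-w$ attains its maximum at some $y\in\{\zeta>0\}$. In the first case, $\sigma(f(y))-c\leq\cM f(y)\leq\cM w(y)\leq\beta$. Also $f\leq f(y)-w(y)\leq f(y)$ on $X$. This proves 1. For 2, use the minimum of $f+w$.
\end{proof}

\begin{lemma}\label{lgrad}
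Suppose that $\cM f=q(x,f)$ and $|f|\leq R$ on $O$, and that $|q|\leq R$, $|\nabla q|\leq R$, $\partial_tq\geq0$ on $O\times[-R,R]$. Then $|\nabla f|\leq C(X,O,g,R)$ on $X$.
\end{lemma}

\begin{proof}
All constants below depend only on $X,O,g,R$. By \eqref{jacobi}, $\Delta_\Gamma\nu\leq C\nu$. Take $\zeta\in C_0^\infty(O)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $X$. Put
$$\varphi=\zeta+\frac{t-R}{4R},\qquad\eta=e^{\lambda\varphi}-1,\qquad\lambda>0 .$$
Then $\varphi\leq\zeta$ on $\Gamma$ and $\varphi\geq1/2$ over $X$. Since $H$ is bounded, $|\Delta_\Gamma\varphi|\leq C$. The function $\eta/\nu$ has a positive maximum at some point $y$. There $\Delta_\Gamma\eta\leq(\eta/\nu)\Delta_\Gamma\nu\leq C\eta$, so
$$\lambda^2|\nG\varphi|^2(y)\leq C(1+\lambda).$$
On the other hand, there is $\nu_0>0$ such that, wherever $\nu\leq\nu_0$,
$$|\nG\varphi|\geq\langle\nG\varphi,\nG t\rangle\geq\frac{1-\nu^2}{4R}-\nu|\nabla\zeta|\geq\frac1{8R}.$$
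Fixing $\lambda$ large, we conclude that $\nu(y)>\nu_0$. Therefore $(e^{\lambda/2}-1)/\nu\leq e^\lambda/\nu_0$ on $X$.
\end{proof}

\section{A stability inequality for steep graphs}

In this section $M$ is noncompact and shielded. We fix a compact set $\Omega$, possibly empty, and assume that $S>0$ on the closure of $U=M\setminus\Omega$.

Choose shields $h_1,h_2,\dots$ such that the sets
$$E_j=\{h_j=+\infty\},\qquad G_j=\{h_j>-\infty\},\qquad B_j=G_j\setminus E_j$$
satisfy $\Omega\subset{\rm int}\,E_1$, $\overline{G_j}\subset{\rm int}\,E_{j+1}$ and $\bigcup E_j=M$. With $G_0=G_{-1}=\emptyset$, put
$$X_j=\overline{G_j}\setminus G_{j-1},\qquad O_j=G_{j+1}\setminus\overline{G_{j-2}}\qquad(j\geq1).$$
Let $\beta_j$ be the constant of Lemma \ref{lheight} for $X_j\subset O_j$. Fix numbers $c_0<c_1<\cdots$ with
\begin{equation}\label{cj}
c_{j-1}>j+\beta_j\qquad(j\geq1).
\end{equation}

We first join the shields into one monotone family.

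\begin{lemma}\label{lfamily}
There are smooth functions $h(x,s)$ on $M\times\R$ and $\omega(x)>0$ on $M$ such that:
\begin{enumerate}
\item $\partial_sh>0$;
\item $h=s-c_j$ for $x\in E_j\setminus G_{j-1}$, and $s-c_{j+1}\leq h\leq s-c_j$ for $x\in B_j$;
\item $\omega\leq S$ and $2|\nabla h|\leq S-\omega+\frac n{n-1}h^2$ on $U\times\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j$, and let $\delta_j$ be the constant in \eqref{shield} for $h_j$. Since $S$ has a positive lower bound on $B_j$, there is $\eps>0$ such that, on $B_j$,
\begin{equation}\label{slack}
(1-\delta_j)\Big(S+\frac n{n-1}y^2\Big)\leq\Big(1-\frac{\delta_j}2\Big)\Big(S+\frac n{n-1}z^2\Big)\quad\text{whenever }|y-z|\leq\eps .
\end{equation}
Let $J=[-c_{j+1}-\eps,-c_j+\eps]$. Take a smooth $\theta_j:\R\to\R$ with $0\leq\theta_j'<1$, equal to $-c_{j+1}$ to the left of $J$ and to $-c_j$ to the right of $J$. On $J$ the function $\theta_j(z)-z$ decreases from $\eps$ to $-\eps$. Define $h=s-c_j$ on $E_j\setminus G_{j-1}$, and
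$$h(x,s)=s+\theta_j\big(h_j(x)-s\big)\quad\text{for }x\in B_j .$$
Since $h_j\to\pm\infty$ at $\partial B_j$, the function $h$ is smooth. It satisfies 1 and 2.

If $\nabla h(x,s)\neq0$, then $x\in B_j$ for some $j$ and $h_j(x)-s\in J$. At such a point $|h-h_j|\leq\eps$ and $|\nabla h|\leq|\nabla h_j|$. By \eqref{shield} and \eqref{slack}, item 3 holds for any smooth positive $\omega$ with $\omega\leq S$ on $U$ and $\omega\leq\delta_jS/2$ on each $B_j$.
\end{proof}

From now on $h$ and $\omega$ are fixed. The only free parameter is a diffeomorphism $\sigma:\R\to\R$ with $\sigma'>0$. The more slowly $\sigma$ grows, the steeper the graph will be.

\begin{proposition}\label{pgraph}
For every such $\sigma$ there is $f\in C^\infty(M)$ with
\begin{equation}\label{jang}
\cM f=h\big(x,\sigma(f)\big)
\end{equation}
and
\begin{equation}\label{trap}
j<\sigma(f)\leq c_{j+2}+\beta_j\quad\text{on }X_j,\qquad j\geq1 .
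\end{equation}
In particular, $f$ is proper and bounded below.
\end{proposition}

\begin{proof}
Fix $k$. By doubling a smooth compact domain, we can embed a neighborhood of $\overline{G_{k-1}}$ isometrically in a closed Riemannian manifold $M_k$ of dimension $n$. Extend $h$ smoothly to $M_k\times\R$ by $h=s-c_k$ outside $G_{k-1}$. Then $|h-s|\leq c_k$. On $M_k$ consider
$$\cM f=\lambda\,h(x,\sigma(f))+(1-\lambda)\,\sigma(f),\qquad0\leq\lambda\leq1 .$$
For $\lambda=0$ there is a constant solution. The derivative of the right side with respect to $f$ is positive. So the linearized operator is invertible, and the set of $\lambda$ for which there is a solution is open. At the extrema of $f$ the equation gives $|\sigma(f)|\leq c_k$. Lemma \ref{lgrad}, with $X=O=M_k$, then bounds $|\nabla f|$, and the De Giorgi--Nash and Schauder estimates bound all higher derivatives. Hence this set is also closed. Let $f_k$ be a solution for $\lambda=1$.

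On $O_j$ we have $s-c_{j+2}\leq h\leq s-c_{j-1}$. For $k\geq j+2$, Lemma \ref{lheight} gives
$$c_{j-1}-\beta_j\leq\sigma(f_k)\leq c_{j+2}+\beta_j\quad\text{on }X_j .$$
So the $f_k$ are locally uniformly bounded. By Lemma \ref{lgrad} and interior regularity, a subsequence converges smoothly on compact sets to a solution of \eqref{jang}. Finally, \eqref{trap} follows from \eqref{cj}.
\end{proof}

Let $\Gamma$ be the graph of this solution. Its conformal Laplacian is $P=-\gamma\Delta_\Gamma+S_\Gamma$, where $\gamma=\frac{4(n-1)}{n-2}$. Put
$$Q(\phi)=\int_\Gamma\big(\gamma|\nG\phi|^2+S_\Gamma\phi^2\big),\qquad e(\phi)=\frac4{n-2}|\nG\phi|^2+\omega\phi^2 .$$

\begin{lemma}[Stability inequality]\label{lstab}
For every $\sigma$ and every Lipschitz function $\phi$ with compact support in $U$,
\begin{equation}\label{stab}
Q(\phi)\geq\int_\Gamma e(\phi).
\end{equation}
\end{lemma}

\begin{proof}
Let $Y=-\nG\log\nu$, so that $-\Delta_\Gamma\nu/\nu={\rm div}_\Gamma Y-|Y|^2$. From \eqref{gauss} and \eqref{jacobi},
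\begin{equation}\label{sy}
S_\Gamma+2\,{\rm div}_\Gamma Y-|Y|^2\geq S+H^2+|A|^2+|Y|^2-2\tau|\nabla h| .
\end{equation}
At a given point choose an orthonormal basis with $\nG t=\tau e_1$. By \eqref{first}, $|Y|\geq\tau|A_{11}|/\nu$. So, by the Cauchy--Schwarz inequality,
$$|A|^2+|Y|^2\geq\frac{A_{11}^2}{\nu^2}+\sum_{i\geq2}A_{ii}^2\geq\frac{H^2}{\nu^2+n-1}=\frac{H^2}{n-\tau^2}.$$
Next,
$$\frac1{n-1}-\frac1{n-\tau^2}\leq\frac{2(1-\tau)}{(n-1)^2}\leq\frac n{n-1}(1-\tau),$$
which gives $1+\frac1{n-\tau^2}\geq\frac n{n-1}\tau$. Recall that $H=h$. By item 3 of Lemma \ref{lfamily}, on $U$ the right side of \eqref{sy} is at least
$$S+\tau\Big(\frac n{n-1}h^2-2|\nabla h|\Big)\geq S-\tau(S-\omega)\geq\omega .$$
Multiply by $\phi^2$ and integrate. Since
$$\int_\Gamma\big(2\,{\rm div}_\Gamma Y-|Y|^2\big)\phi^2=-\int_\Gamma\big(4\phi\langle Y,\nG\phi\rangle+|Y|^2\phi^2\big)\leq4\int_\Gamma|\nG\phi|^2$$
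and $\gamma-4=\frac4{n-2}$, we obtain \eqref{stab}.
\end{proof}

Now let $\ell_1,\ell_2,\dots$ be integers larger than $6$. Put $T_0=0$ and $T_j=\ell_1+\dots+\ell_j$, and take $\sigma$ with $\sigma(T_j)=j$ for all $j\geq0$. By \eqref{trap}, $t>0$ on $\Gamma$. We cut $\Gamma$ into slabs, some of which may be empty:
$$Z_k=\Gamma\cap\{k-1<t\leq k\},\qquad Z_k^*=Z_{k-1}\cup Z_k\cup Z_{k+1}.$$
We say that the integer $k\geq1$ has \emph{level} $j$ if $T_{j-1}<k\leq T_j$. We write $\|\cdot\|_k$ for the norm of $L^{2n/(n-2)}(Z_k)$.

\begin{lemma}\label{lunif}
There are constants $1\leq C_1\leq C_2\leq\cdots$, independent of the $\ell_i$ and of $\sigma$, such that for every $k$ of level $j$:
\begin{enumerate}
\item $\omega\geq1/C_j$, $S_\Gamma\leq C_j$ and $|\Delta_\Gamma t|\leq C_j$ on $Z_k^*$;
\item ${\rm Vol}(Z_k)\leq C_j$;
\item $\|\phi\|_k^2\leq C_j\int_{Z_k^*}e(\phi)$ for every locally Lipschitz function $\phi$ on $\Gamma$.
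\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{trap}, $\{f\leq T_{j+1}\}$ is a compact subset of $G_j$. It contains $Z_k^*$. By \eqref{jang} and \eqref{trap}, $|H|$ is bounded on $G_j$ independently of $\sigma$. So 1 follows from \eqref{first} and \eqref{gauss}.

The function $\zeta=\min\{1,\max\{k-f,0\}\}$ has compact support in $G_j$. Integrating by parts on $(M,g)$,
$${\rm Vol}(Z_k)=\int_{\{k-1<f\leq k\}}\big(\nu+\nu|\nabla f|^2\big)\leq{\rm Vol}_g(G_j)+\int_M\zeta\,\cM f .$$
This gives 2.

By Nash's theorem, a neighborhood of $\overline{G_j}$ embeds isometrically in some $\R^m$. Fix such an embedding. The part of $\Gamma$ over $G_j$ becomes a submanifold of $\R^{m+1}$ whose mean curvature vector $\vec H$ is bounded independently of $\sigma$. For functions $\psi$ with compact support in this part, the Michael--Simon inequality \cite{MS} gives
$$\Big(\int_\Gamma|\psi|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}\leq C(n)\int_\Gamma\big(|\nG\psi|^2+|\vec H|^2\psi^2\big).$$
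Take $\psi=\chi(t)\phi$, where $\chi$ is $1$-Lipschitz, equals $1$ on $[k-1,k]$ and vanishes outside $(k-2,k+1)$. Together with the lower bound on $\omega$, this gives 3.
\end{proof}

\section{A conformal deformation and completeness}

\begin{theorem}\label{tmain}
Let $M^n$, $n\geq3$, be a shielded Riemannian manifold, not necessarily complete.
\begin{enumerate}
\item If $S>0$ on $M$, then $M$ carries a complete metric with $S\geq1$.
\item If $S>0$ outside a compact set, then $M$ carries a complete metric with $S\geq1$ outside a compact set.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $M$ is noncompact. We use Section 3, with $\Omega=\emptyset$ in the first case. Let $p=\frac{n+2}{n-2}$. The metric $v^{4/(n-2)}g_\Gamma$ has scalar curvature $v^{-p}Pv$. We will solve $Pv=v^p+F$ on $U$ for a small function $F>0$, and then bound $v$ from below on long necks.

\medskip
\noindent\emph{Step 1: the constants.} Define
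$$\mu_j=(4\gamma C_j)^{-1/2},\qquad D_j=\frac{3C_j^2}{1-e^{-2\mu_j}},\qquad\eta_j=\frac{(6C_j)^{-(n-2)/2}}{16\,C_j}.$$
The sequence $\eta_j$ is non-increasing and less than $1$. Define $\eps_j,\alpha_j>0$ by
$$\eps_j^2D_j=2^{-j-1}\eta_{j+1},\qquad\alpha_j=\frac{\eps_j}{(4\gamma+1)C_j}.$$
None of these numbers depends on the $\ell_i$. So we may now choose each $\ell_j$ so large that
\begin{equation}\label{long}
e^{-2\mu_j\ell_j}\leq\eta_{j+1},\qquad(\ell_j-6)\,(\alpha_j/2)^{\frac2{n-2}}\geq1 .
\end{equation}
Fix a corresponding $\sigma$ and a graph $\Gamma$. Let $F$ be a smooth positive function of $t$ with $F\leq\eps_j$ on $(T_{j-1},T_j]$ and $F=\eps_j$ on $[T_{j-1}+1,T_j-1]$.

\medskip
\noindent\emph{Step 2: exponential weights.} We use weights of Agmon type. Let $d(t)$ be continuous, with slope $\mu_j$ on $[T_{j-1},T_j]$. For $k\geq1$ put
$$\psi_k=\exp\Big(-{\rm dist}\big(d(t),[d(k-1),d(k)]\big)\Big).$$
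Then $\psi_k=1$ on $Z_k$. Since $|\nG t|\leq1$, the definition of $\mu_j$ gives
\begin{equation}\label{agmon}
\gamma|\nG\psi_k|^2\leq\tfrac14\,\omega\psi_k^2\quad\text{almost everywhere}.
\end{equation}
We claim that, for $k$ of level $j$,
\begin{equation}\label{source}
\int_\Gamma\frac{F^2\psi_k^2}{\omega}\leq\eta_j .
\end{equation}

Fix a level $i$. If $m$ has level $i$, and exactly $l$ integers of level $i$ lie strictly between $m$ and $k$, then $\psi_k\leq e^{-\mu_il}$ on $Z_m$. Each value of $l$ occurs for at most three $m$. By Lemma \ref{lunif}, the slabs of level $i$ therefore contribute at most $\eps_i^2D_i=2^{-i-1}\eta_{i+1}$ to the integral.

For $i\geq j-1$ this is at most $2^{-i-1}\eta_j$. For $i\leq j-2$, all of level $j-1$ lies between $m$ and $k$, so we gain a further factor $e^{-2\mu_{j-1}\ell_{j-1}}\leq\eta_j$. Summing over $i$ proves \eqref{source}.

\medskip
\noindent\emph{Step 3: the equation.} Exhaust $U$ by relatively compact open sets $U_1\subset U_2\subset\cdots$ with smooth boundary. By \eqref{stab}, $Q$ is coercive on $H^1_0(U_m)$. So the Dirichlet problem for $P$ on $U_m$ is uniquely solvable, and the comparison principle holds. Put $v_0=0$, and let $v_m$ solve
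$$Pv_m=v_{m-1}^p+F\ \text{ in }U_m,\qquad v_m=0\ \text{ on }\partial U_m .$$
Extended by zero, $v_m$ is Lipschitz with compact support in $U$. By comparison and induction, $0\leq v_{m-1}\leq v_m$. We prove by induction on $m$ that
\begin{equation}\label{small}
\|v_m\|_k^{4/(n-2)}\leq\frac1{6C_j}\quad\text{for all $j$ and all $k$ of level $j$.}
\end{equation}

Assume this for $v_{m-1}$, and let $\phi$ be Lipschitz with compact support in $U$. H\"older's inequality, item 3 of Lemma \ref{lunif} and \eqref{stab} give
\begin{equation}\label{form}
\int_\Gamma v_{m-1}^{p-1}\phi^2\leq\sum_k\|v_{m-1}\|_k^{4/(n-2)}\|\phi\|_k^2\leq\frac16\sum_k\int_{Z_k^*}e(\phi)\leq\frac12Q(\phi).
\end{equation}
Now fix $k$ of level $j$ and take $\phi=\psi_kv_m$. We integrate by parts and use $Pv_m\leq v_{m-1}^{p-1}v_m+F$:
\begin{align*}
Q(\phi)&=\int_{U_m}\psi_k^2\,v_mPv_m+\gamma\int_\Gamma v_m^2|\nG\psi_k|^2\\
&\leq\int_\Gamma v_{m-1}^{p-1}\phi^2+\int_\Gamma F\psi_k\phi+\frac14\int_\Gamma\omega\phi^2\\
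&\leq\frac34Q(\phi)+\eta_j^{1/2}Q(\phi)^{1/2}.
\end{align*}
The second line uses \eqref{agmon}, and the third uses \eqref{form}, \eqref{source} and \eqref{stab}. Hence $Q(\phi)\leq16\eta_j$. It follows that $\|v_m\|_k^2\leq16C_j\eta_j$, which is \eqref{small}. It also follows that $\int_{Z_k}e(v_m)\leq16\eta_j$.

Thus $v_m$ increases to a function $v\in H^1_{\rm loc}$, which is a weak solution of
\begin{equation}\label{yamabe}
Pv=v^p+F\quad\text{on }U .
\end{equation}
The Brezis--Kato lemma (\cite{BK}, \cite[Lemma B.3]{St}) says that a function $v\in H^1_{\rm loc}$ with $|\Delta v|\leq q\,(1+|v|)$, $q\in L^{n/2}_{\rm loc}$, lies in $L^s_{\rm loc}$ for all $s<\infty$. It applies because $v^{p-1}\in L^{n/2}_{\rm loc}$. Elliptic regularity then gives $v\in C^2(U)$. At a zero of $v$ we would have $Pv\leq0<F$. So $v$ is positive, and hence smooth, on $U$. By \eqref{yamabe}, the metric
$$\bar g=v^{\frac4{n-2}}\,(g+df^2)$$
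has scalar curvature $1+Fv^{-p}>1$ on $U$. If $\Omega\neq\emptyset$, we redefine $v$ on a compact neighborhood of $\Omega$ so that it is smooth and positive on $M$.

\medskip
\noind\emph{Step 4: completeness.} For $j$ large, the compact neck
$$W_j=\Gamma\cap\{T_{j-1}+1\leq t\leq T_j-1\}$$
lies in the region where \eqref{yamabe} holds. On it, $(-\gamma\Delta_\Gamma+C_j)v\geq Pv\geq\eps_j$. Consider
$$w=\alpha_j\big(1-e^{T_{j-1}+1-t}-e^{t-T_j+1}\big).$$
On $W_j$ we have $w\leq\alpha_j$ and $|\Delta_\Gamma w|\leq2\alpha_j(1+C_j)\leq4\alpha_jC_j$. Therefore
$$(-\gamma\Delta_\Gamma+C_j)w\leq(4\gamma+1)C_j\alpha_j=\eps_j .$$
Also $w<0<v$ on $\partial W_j$. The maximum principle gives $v\geq w$ on $W_j$. In particular,
$$v\geq\alpha_j(1-2e^{-2})\geq\alpha_j/2\quad\text{where }T_{j-1}+3\leq t\leq T_j-3 .$$
By \eqref{long} and $|\nG t|\leq1$, a curve that crosses this last region has $\bar g$-length at least $1$. Since $t$ is proper and bounded below on $\Gamma$, a divergent curve crosses all but finitely many of these regions. Hence $\bar g$ is complete.
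\end{proof}

\section{On the problems of Fischer-Colbrie--Schoen and Gromov}

We now construct shields from the operator $L$. For $a\geq\frac{n-1}{2n}$ put
$$b=2a(n-1)-(n-2)\geq\frac1n,\qquad\kappa=\frac n{n-1}-\frac1{(n-1)b}=\frac{2an-(n-1)}{b}.$$
Thus $\kappa>0$ exactly when $a>\frac{n-1}{2n}$, and then $\Lambda(n,a)=a/(2\kappa)$.

Given a smooth $u>0$, let
$$\tilde g=e^{2\varphi}g,\qquad\varphi=\frac{\log u}{a(n-1)}.$$
We have
\begin{align*}
e^{2\varphi}\tilde S&=S-2(n-1)\Delta\varphi-(n-1)(n-2)|\nabla\varphi|^2,\\
\frac2a\,\frac{\Delta u}u&=2(n-1)\Delta\varphi+2a(n-1)^2|\nabla\varphi|^2 .
\end{align*}
So, wherever $Lu\leq0$,
\begin{equation}\label{conf}
e^{2\varphi}\tilde S\geq\frac{2V}a+(n-1)\,b\,|\nabla\varphi|^2 .
\end{equation}
The metric $\tilde g$ may be incomplete. However, the gradient term in \eqref{conf} will allow us to shield it.

\begin{lemma}\label{lshield}
Let $a>\frac{n-1}{2n}$ and $\Lambda'>\Lambda(n,a)$. Let $q>0$ be smooth on $[\rho_1,\rho_2]$, and let $y$ be a solution of $y''+qy=0$ with consecutive zeros $\rho_1,\rho_2$. Let $\rho$ be a smooth function on $M$ such that $|\nabla\rho|\leq1$ and $\{\rho\leq\rho_2\}$ is compact. Suppose that
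$$Lu\leq0\quad\text{and}\quad V\geq4\Lambda'q(\rho)\qquad\text{on }\{\rho_1\leq\rho\leq\rho_2\}.$$
Then $(M,\tilde g)$ has a shield equal to $+\infty$ on $\{\rho\leq\rho_1\}$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ so small that
$$\kappa_\delta=(1-\delta)\frac n{n-1}-\frac1{(1-\delta)(n-1)b}$$
satisfies $2(1-\delta)\kappa_\delta\Lambda'\geq a$. On $(\rho_1,\rho_2)$ the function $z=2y'/(\kappa_\delta y)$ decreases from $+\infty$ to $-\infty$, and $-2z'=4q/\kappa_\delta+\kappa_\delta z^2$. Hence $h=z(\rho)$ satisfies
$$2|\nabla h|\leq(1-\delta)\frac{2V}a+\kappa_\delta h^2\quad\text{on }\{\rho_1<\rho<\rho_2\}.$$
Let $\tilde h=e^{-\varphi}h$ on this set. Extend it by $+\infty$ on $\{\rho\leq\rho_1\}$ and by $-\infty$ on $\{\rho\geq\rho_2\}$. Where $\tilde h$ is finite, \eqref{conf} gives
\begin{align*}
2e^{2\varphi}|d\tilde h|_{\tilde g}&\leq2|\nabla h|+2|h||\nabla\varphi|\\
&\leq2|\nabla h|+(1-\delta)(n-1)b|\nabla\varphi|^2+\frac{h^2}{(1-\delta)(n-1)b}\\
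&\leq(1-\delta)\,e^{2\varphi}\Big(\tilde S+\frac n{n-1}\tilde h^2\Big).
\end{align*}
Finally, $\tilde S>0$ on $\{\rho_1\leq\rho\leq\rho_2\}$ by \eqref{conf}.
\end{proof}

Below, $r$ is the distance to a fixed point. Conditions at infinity are void when $M$ is compact.

\begin{theorem}\label{tL}
Let $M^n$, $n\geq3$, be complete, and let $L=\Delta+V-aK$, where
$$a>\frac{n-1}{2n},\qquad\liminf_{r\to\infty}r^2V>\Lambda(n,a).$$
\begin{enumerate}
\item If $V>0$ and $L$ is non-positive on $M$, then $M$ carries a complete metric with $S\geq1$.
\item If $L$ is non-positive outside a compact set, then $M$ carries a complete metric with $S\geq1$ outside a compact set.
\end{enumerate}
\end{theorem}

\begin{proof}
Take a smooth $u>0$ on $M$ with $Lu\leq0$ everywhere in the first case, and outside a compact set in the second. By \eqref{conf}, $\tilde S>0$ everywhere or outside a compact set, respectively. By Theorem \ref{tmain}, it suffices to show that $\tilde g$ is shielded. We may assume that $M$ is noncompact.

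For each $\eps\in(0,1)$, smoothing $r$ as in \cite{GW} gives a smooth $\rho$ with $|\nabla\rho|\leq1$ and $\rho\geq(1-\eps)r-1$. By completeness its sublevel sets are compact. If $\eps$ is small, there are $\mu>0$ and $\Lambda'>\Lambda(n,a)$ such that
$$V\geq\Lambda'\,\frac{1+4\mu^2}{\rho^2}$$
outside a compact set. Let $q(\rho)=(1+4\mu^2)/(4\rho^2)$. The equation $y''+qy=0$ has the solution $y=\sqrt\rho\,\sin(\mu\log\rho)$, whose zeros are unbounded. So Lemma \ref{lshield} gives a shield around every compact set.
\end{proof}

\begin{theorem}\label{tG}
If $M^n$, $n\geq3$, has a complete metric with $S>0$ and $\liminf_{r\to\infty}r^2S>\frac{n-1}{n}$, then it has a complete metric with $S\geq1$.
\end{theorem}

\begin{proof}
Take $V=aS/2$, so that $L=\Delta$ is non-positive. By \eqref{Lambda}, $2\Lambda(n,a)/a\to\frac{n-1}n$ as $a\to\infty$. Hence Theorem \ref{tL} applies for large $a$.
\end{proof}

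\begin{remark}{\rm
In this last proof one can take $u=1$. It then shows that every complete metric with $S\geq1$ is shielded. So the existence of a shielded metric with $S>0$ is both necessary and sufficient for the existence of a complete metric with $S\geq1$.}
\end{remark}

A lower bound for $V$ is only needed on a sequence of bands. In the next statement, the constant $2\pi\sqrt{\Lambda(n,a)/c}$ reduces for $n=2$ to the one in the Distance Lemma of \cite{MPR}.

\begin{corollary}
Let $L$ be non-positive on $M^n$, $n\geq3$, with $a>\frac{n-1}{2n}$ and $V>0$. Suppose that every compact set lies in a compact set $X$ for which there are $c>0$ and
$$\ell>2\pi\sqrt{\Lambda(n,a)/c}$$
such that $\{0<{\rm dist}(\cdot,X)<\ell\}$ is relatively compact and $V\geq c$ on it. Then $M$ carries a complete metric with $S\geq1$.
\end{corollary}

\begin{proof}
Let $\rho$ be smooth, with $|\nabla\rho|\leq1$, and within $\eps$ of $\min\{{\rm dist}(\cdot,X),\ell\}$. For small $\eps$, Lemma \ref{lshield} applies with $\rho_1=2\eps$, $\rho_2=\ell-2\eps$ and $q=\pi^2/(\ell-4\eps)^2$. Now use Theorem \ref{tmain}.
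\end{proof}

Next we show that the constants are optimal. The use of $\R^2\times T^{n-2}$ as a test case goes back to \cite{G1}. Item 1 for $n=3$ is essentially in \cite{Ch}.

\begin{proposition}\label{psharp}
The manifold $M=\R^2\times T^{n-2}$ has no complete metric with $S\geq1$. However, it has
\begin{enumerate}
\item a complete metric with $S>0$ and $r^2S\to\frac{n-1}n$;
\item for each $a>\frac{n-1}{2n}$, a complete metric and a potential $V>0$ such that $L$ is non-positive and $r^2V\to\Lambda(n,a)$;
\item for each $0<a\leq\frac{n-1}{2n}$, a complete metric and a potential with $\inf V>0$ such that $L$ is non-positive.
\end{enumerate}
\end{proposition}

\begin{proof}
In any complete metric, the end of $M$ contains bands $T^{n-1}\times[0,1]$ of arbitrarily large width. If $S\geq1$, the width of such a band is bounded in terms of $n$ (\cite{G1}; see \cite{Z} for a proof valid in every dimension). This proves the first claim.

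For the examples, take smooth functions $h,\xi_0,\dots,\xi_{n-1}$ of $\rho>0$ with $\sum_{i\geq0}\xi_i=1$. Define positive functions $\phi_i(\rho)$, $u(\rho)$ and a metric by
$$\frac{\phi_i'}{\phi_i}=\xi_ih,\qquad\frac{u'}u=a\,\xi_0h,\qquad g=d\rho^2+\sum_{i=1}^{n-1}\phi_i^2\,d\theta_i^2 .$$
Near $\rho=0$ we take $h=\cot\rho$, $\xi_1=1$ and the other $\xi_i$ equal to zero. There we take $\phi_1=\sin\rho$, and $u$ and the other $\phi_i$ equal to $1$. Then $g$ is a smooth complete metric on $M$, $u$ is smooth, and $r-\rho$ is bounded.

With $m=(1-\xi_0)h$ we have $S=-2m'-m^2-h^2\sum_{i\geq1}\xi_i^2$ and $\Delta u=u''+mu'$. Therefore
$$W:=S-\frac2a\,\frac{\Delta u}u=-2h'-\mathcal E h^2,\qquad\mathcal E=1+(2a-1)\xi_0^2+\sum_{i\geq1}\xi_i^2 .$$
For $V=aW/2$ we get $Lu=0$, so $L$ is non-positive. Near $\rho=0$ we have $W=2$. In terms of $z=1/h$,
$$W=(2z'-\mathcal E)/z^2 .$$

Suppose that the $\xi_i$ have been chosen so that $\mathcal E$ equals a constant $\mathcal E_\infty>0$ for large $\rho$. Continue $z=\tan\rho$ so that $2z'>\max\{\mathcal E,0\}$ for all $\rho>0$, and $z'=\mathcal E_\infty$ for large $\rho$. Then $W>0$ and $\rho^2W\to1/\mathcal E_\infty$.

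For 1, take $\xi_0\equiv0$, and $\xi_i=\frac1{n-1}$ for $i\geq1$ and $\rho$ large. Then $W=S$ and $\mathcal E_\infty=\frac n{n-1}$.

For 2, take $\xi_0=1/b$ and $\xi_i=(2a-1)/b$, $i\geq1$, for $\rho$ large. Then $\mathcal E_\infty=1+(2a-1)/b=\kappa$.

For 3, suppose first that $a=\frac{n-1}{2n}$. The last choice gives $\mathcal E=0$ for $\rho\geq\rho_0$, say. Choose $z$ as above up to $\rho_0+1$. Then continue $h$ so that $h'<0$, with $h'=-1$ for large $\rho$. This gives $\inf W>0$. Finally, if $\Delta+V-aK$ is non-positive, then so is $\Delta+\lambda V-\lambda aK$ for $0<\lambda<1$.
\end{proof}

\begin{remark}\label{rconf}{\rm
The metric in Theorem \ref{tL} cannot always be chosen conformal to $g$. For $n\geq4$, let $M$ be the product of the hyperbolic plane with a round $(n-2)$-sphere, whose radius is chosen so that $S=-\eps$. Then $L$ is non-positive for $V=\frac14-\frac{a\eps}2$, which is positive for small $\eps>0$. If $v^{4/(n-2)}g$ has non-negative scalar curvature, then $\gamma\Delta v+\eps v\leq0$. By Sturm comparison, the mean of $v$ over the product of a geodesic circle with the sphere decays exponentially in the radius of the circle. By Jensen's inequality, so does the mean of $v^{2/(n-2)}$. Hence some radial ray has finite length.}
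\end{remark}

\section{Applications to stable hypersurfaces}

Let $M^n$ be a two-sided hypersurface immersed in $\widehat M^{n+1}$, with constant mean curvature $H={\rm tr}\,A$. By the Gauss equation, its Jacobi operator is
$$\Delta+|A|^2+\widehat{\rm Ric}(N,N)=\Delta+\tfrac12\big(\widehat S+H^2+|A|^2\big)-K .$$
We call $M$ stable if this operator is non-positive. If $M$ has finite index, then it is stable outside a compact set \cite{FC}. Since $\Lambda(n,1)=\frac n{2(n+1)}$, Theorem \ref{tL} gives the following.

\begin{theorem}\label{tstable}
Let $M^n$, $n\geq3$, be a complete two-sided hypersurface of constant mean curvature such that
$$\liminf_{r\to\infty}\,r^2\big(\widehat S+H^2+|A|^2\big)>\frac n{n+1}.$$
If $M$ is stable and $\widehat S+H^2+|A|^2>0$, then $M$ carries a complete metric with $S\geq1$. If $M$ has finite index, then it carries a complete metric with $S\geq1$ outside a compact set.
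\end{theorem}

Both curvature hypotheses hold when $\inf\widehat S+H^2>0$. Since intrinsic distances dominate ambient ones, they also hold when $\widehat M$ satisfies the hypothesis of Theorem \ref{tG} in dimension $n+1$.

In particular, we can say exactly which manifolds occur as stable minimal hypersurfaces.

\begin{corollary}\label{cdescent}
A manifold of dimension $n\geq3$ can be immersed as a complete two-sided stable minimal hypersurface in some manifold with $\widehat S\geq1$ if and only if it carries a complete metric with $S\geq1$.
\end{corollary}

\begin{proof}
One implication is Theorem \ref{tstable}. For the other, take a slice of $M\times\R$.
\end{proof}

Iterated descent is usually recorded by warped products with tori, as in \cite{G2}. These give no new manifolds either.

\begin{corollary}
Let $(M^n,g)$, $n\geq3$, be complete, and let $u_1,\dots,u_k$ be smooth positive functions on $M$. If the metric $g+\sum u_i^2\,d\theta_i^2$ on $M\times T^k$ has scalar curvature at least $1$, then $M$ carries a complete metric with $S\geq1$.
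\end{corollary}

\begin{proof}
With $u=(u_1\cdots u_k)^{1/2}$, that scalar curvature equals $S-4\Delta u/u-\sum|\nabla\log u_i|^2$. Hence $\Delta+\frac14-\frac12K$ is non-positive. Since $\frac12>\frac{n-1}{2n}$, Theorem \ref{tL} applies.
\end{proof}

\end{document}
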